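\documentclass[a4paper]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\calL}{\mathcal L}
\newcommand{\calB}{\mathcal B}
\newcommand{\ind}{\mathbf 1}
\newcommand{\ee}{\epsilon}
\newcommand{\sloc}{\mathrm{sloc}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

\begin{document}
\title{A sharp spectral multiplier theorem on the discrete Heisenberg group and diffusion in Harper's model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the standard Laplacian on the discrete Heisenberg group satisfies a Mihlin--H\"ormander theorem under a H\"older condition of any order $s>3/2$, and that $3/2$ cannot be lowered. Volume growth gives only $s>2$. The proof depends on moment estimates for the critical almost Mathieu operator, and these determine its diffusion exponent. For almost every frequency, the mean square displacement averaged over phase and time is $T^{1+o(1)}$. For frequencies of bounded type it lies between $cT$ and $CT\log T$. Whether the logarithm can be removed is left open.
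\end{abstract}

\section{Introduction and main results}

Let $\calL$ be a nonnegative self-adjoint operator on an $L^2$ space. The spectral multiplier problem asks how smooth a bounded function $F$ must be for $F(\calL)$ to act boundedly on $L^p$. Choose $0\ne\chi\in C_c^\infty((0,\infty))$, let $C^s$ be the H\"older--Zygmund space of order $s>0$, and put
\[
\norm F_{C^s,\sloc}=\sup_{r>0}\norm{\chi F(r\cdot)}_{C^s(\R)}.
\]
We denote by $\varsigma(\calL)$ the infimum of those $s$ for which this norm controls $\norm{F(\calL)}_{p\to p}$ for every $1<p<\infty$. On $\R^d$ the classical value is $d/2$ \cite{Hor}.

On a stratified Lie group of homogeneous dimension $Q$, Christ and Mauceri--Meda \cite{Chr,MM} proved $\varsigma\le Q/2$. Hebisch and M\"uller--Stein \cite{Heb,MS} discovered that volume growth can overestimate the threshold: on the three-dimensional Heisenberg group, $Q=4$ but $\varsigma=3/2$. Half the topological dimension is always a lower bound \cite{MMN}, and Han and Yang \cite{HY} recently showed that it is attained on the Engel group. For finitely generated groups with polynomial growth of degree $Q$, the bound $Q/2$ is due to Alexopoulos \cite{Ale1,Ale2}. As far as we know, it has remained open whether this bound can be improved on any such group.

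We consider the discrete Heisenberg group $\Gamma=\Z^3$, with product
\begin{equation}\label{law}
(x,y,z)(x',y',z')=(x+x',y+y',z+z'+xy'),
\end{equation}
generating set $\Sigma=\{(\pm1,0,0),(0,\pm1,0)\}$, and Laplacian
\[
\calL f(g)=\sum_{\gamma\in\Sigma}\bigl(f(g)-f(g\gamma)\bigr).
\]
Here $Q=4$, so the known bound is $\varsigma(\calL)\le2$.

\begin{theorem}\label{ThmA}
Let $F$ be a bounded Borel function. If $s>3/2$, then
\[
\norm{F(\calL)}_{\ell^1\to\ell^{1,\infty}}\le C_s\norm F_{C^s,\sloc}.
\]
If $1<p<\infty$ and $s>3|1/p-1/2|$, then
\[
\norm{F(\calL)}_{\ell^p\to\ell^p}\le C_{p,s}\norm F_{C^s,\sloc}.
\]
The first estimate fails for $s<3/2$, and the second fails for $s<3|1/p-1/2|$. In particular, $\varsigma(\calL)=3/2$.
\end{theorem}

On the continuous Heisenberg group, Fourier transformation produces harmonic oscillators. On $\Gamma$ it turns $4-\calL$ into Harper's model, the family of critical almost Mathieu operators
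\[
h_{\alpha,\theta}u(x)=u(x+1)+u(x-1)+2\cos\bigl(2\pi(\theta+\alpha x)\bigr)u(x)
\]
on $\ell^2(\Z)$, with $\alpha,\theta\in\T=\R/\Z$. The potential has infinitely many wells, and we must know how fast a particle tunnels through them. This is measured by
\[
M_\alpha(t)=\int_\T\sum_{x\in\Z}x^2\bigl|e^{-ith_{\alpha,\theta}}\delta_0(x)\bigr|^2\,d\theta,
\qquad
\overline M_\alpha(T)=\frac2T\int_0^\infty e^{-2t/T}M_\alpha(t)\,dt.
\]

The growth of these quantities is an old problem in its own right. The computations of Hiramoto--Abe and Geisel--Ketzmerick--Petschel \cite{HA,GKP} showed approximately linear growth of the second moment at the golden mean. Pi\'echon's scaling theory \cite{Pie}, combined with Thouless's law for the total bandwidth \cite{Tho}, predicts exactly the diffusive exponent. On the rigorous side, the spectrum at irrational $\alpha$ has measure zero \cite{Las,AK}, and Jitomirskaya and Krasovsky \cite{JK} proved that its Hausdorff dimension is at most $1/2$. Bellissard, Guarneri and Schulz-Baldes \cite{BGS} bounded phase-averaged transport from below by multifractal dimensions of the density of states. We know of no earlier proof of either the upper or the lower diffusive bound.

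Write $\norm\cdot_\T$ for the distance to $\Z$, and consider the condition
\begin{equation}\label{DC}
\norm{q\alpha}_\T\ge c_0q^{-\nu}\qquad\text{for all integers }q\ge1.
\end{equation}

\begin{theorem}\label{ThmB}
Suppose that \eqref{DC} holds with $c_0>0$ and $1\le\nu<2$. There are $c,C>0$, depending only on $c_0$ and $\nu$, such that for all $T\ge2$,
\begin{align*}
cT&\le\overline M_\alpha(T)\le CT\log T&&\text{if }\nu=1,\\
cT^{2/\nu-1}&\le\overline M_\alpha(T)\le CT^{2-1/\nu}&&\text{if }1<\nu<2.
\end{align*}
The upper bounds also hold for $M_\alpha(T)$. Consequently, if for every $\nu>1$ condition \eqref{DC} holds with some $c_0>0$, then
\begin{equation}\label{exponent}
\lim_{T\to\infty}\frac{\log\overline M_\alpha(T)}{2\log T}=\frac12.
\end{equation}
\end{theorem}

The case $\nu=1$ contains all quadratic irrationals. Formula \eqref{exponent} holds for almost every $\alpha$ and, by Roth's theorem, for every algebraic irrational. The lower bounds use the averages in both $\theta$ and $t$; we claim none for an individual phase. Our proofs also use the particular generating set $\Sigma$.

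\medskip
\noindent\textbf{Open problem.} Is $M_\alpha(t)=O(t)$ when \eqref{DC} holds with $\nu=1$?
\medskip

Our work is motivated by, and has parallels with, that of Han and Yang \cite{HY}. They read moments of a kernel as parameter derivatives of functions of a one-dimensional operator with more than one well. They estimate the resulting divided differences in a mean square sense, and they treat two wells exchanged by a reflection together, so that the small tunnelling gaps are never inverted. A coordinate then costs fewer derivatives of $F$ than its homogeneous degree. We obtain a similar gain for an operator with Cantor spectrum. If $|F|\le1$ and $\widehat F$ is supported in $[-t,t]$, we show that the kernel $K_F$ of $F(\calL)$ satisfies
\begin{equation}\label{weighted}
\sum_{|x|+|y|\ge R}\ \sum_{z}|K_F(x,y,z)|^2\le C\,\frac{t\log(2R)}{R^2},\qquad R=1,2,\dots
\end{equation}
Thus a horizontal coordinate costs half a derivative. The use of horizontal weights goes back to \cite{Heb}.

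The reflected wells become visible in the chiral gauge, in which Harper's model is a Jacobi matrix with hopping amplitudes $2|\sin\pi(\phi+n\alpha)|$. This representation appears in \cite{MZ}, and cutting it at its weak bonds is the idea behind the dimension bound of \cite{JK}. We bound the current through a weak bond and average over $\phi$. This gives the upper bounds in Theorem~\ref{ThmB}, and a further average over $\alpha$ gives \eqref{weighted}. At $\phi=0$ the matrix splits into two mirror images, and its $\phi$-derivative couples them by an operator of rank two. This yields lower bounds for the derivative of the resolvent whose sum over spectral windows is explicit. It plays the part of the Last--Wilkinson sum rule for rational frequencies \cite{LW}. The large sieve converts these operator norm bounds into bounds for second moments.

Section~\ref{S2} sets up the Fourier reductions and the functional calculus. Section~\ref{S3} proves the estimates across weak bonds, and Section~\ref{S4} completes the proof of Theorem~\ref{ThmB}. Section~\ref{S5} derives kernel bounds that are uniform at the bottom of the spectrum, where the wells move apart. Theorem~\ref{ThmA} is proved in Section~\ref{S6}.

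\section{Fourier reduction and functional calculus}\label{S2}

We write $e(\theta)=e^{2\pi i\theta}$. The trace norm and the Hilbert--Schmidt norm are denoted by $\norm\cdot_{\mathrm{tr}}$ and $\norm\cdot_{\mathrm{HS}}$. For $t>0$, let $\calB_t$ be the set of continuous functions $F$ on $\R$ with $|F|\le1$ and Fourier transform supported in $[-t,t]$, normalized so that $E\mapsto e^{-itE}$ belongs to $\calB_t$. Such functions are entire, and $|F^{(k)}|\le t^k$ on $\R$ by Bernstein's inequality.

Let $\rho$ be the word length on $\Gamma$. If $\rho(x,y,z)\le k$, then $|x|+|y|\le k$ and $|z|\le k^2$. Balls of radius $k\ge1$ have cardinality comparable to $k^4$. With $K_F=F(\calL)\delta_0$ we have
\[
F(\calL)f(g)=f*K_F(g)=\sum_vf(v)K_F(v^{-1}g),\qquad K_F(g^{-1})=K_F(g).
\]
We write $K_{F,r}$ for the kernel of $F(r^2\calL)$.

\subsection{Two Fourier reductions}

On $\ell^2(\Z^2)$ define
\[
U\varphi(x,y)=\varphi(x+1,y),\qquad V\varphi(x,y)=e(\alpha x)\varphi(x,y+1),\qquad H_\alpha=U+U^*+V+V^*.
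\]
Then $UV=e(\alpha)VU$. The transform $f\mapsto\sum_zf(x,y,z)e(-\alpha z)$ takes $\calL$ to the direct integral of the operators $4-H_\alpha$. Hence
\begin{equation}\label{planch}
\sum_z|K_F(x,y,z)|^2=\int_\T|F(4-H_\alpha)\delta_0(x,y)|^2\,d\alpha.
\end{equation}
Let $X,Y$ denote multiplication by $x,y$. The unitary operator $\mathcal R\varphi(x,y)=e(-\alpha xy)\varphi(-y,x)$ fixes $\delta_0$ and satisfies $U\mathcal R=\mathcal RV$, $V\mathcal R=\mathcal RU^*$ and $X\mathcal R=\mathcal RY$. It therefore commutes with $H_\alpha$, and for $A=F(H_\alpha)$,
\begin{equation}\label{rot}
|A\delta_0(x,y)|=|A\delta_0(-y,x)|,\qquad\norm{[X,A]}=\norm{[Y,A]}.
\end{equation}

The first reduction is $\varphi\mapsto\sum_y\varphi(x,y)e(-y\theta)$. It takes $H_\alpha$ to the direct integral of the $h_{\alpha,\theta}$, so that $M_\alpha(t)=\norm{Xe^{-itH_\alpha}\delta_0}^2$. Translation by $k$ conjugates $h_{\alpha,\theta}$ to $h_{\alpha,\theta+k\alpha}$. The fibres $A_\theta=F(h_{\alpha,\theta})$ thus satisfy
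\begin{equation}\label{cov}
A_\theta(x+k,x'+k)=A_{\theta+k\alpha}(x,x'),\qquad A_\theta(x,0)=\sum_yA\delta_0(x,y)\,e(-y\theta).
\end{equation}

The second reduction is the chiral gauge. Define a unitary map onto $L^2(\T;\ell^2(\Z))$ by
\[
\mathcal C\varphi(n,\phi)=\sum_y(-1)^y\,e\bigl(-y\phi-\tfrac12\alpha y(y-1)\bigr)\,\varphi(n-y,y).
\]
Substitution gives
\[
\mathcal CU\varphi(n,\phi)=\mathcal C\varphi(n+1,\phi),\qquad
\mathcal CV\varphi(n,\phi)=-e(\phi+n\alpha)\,\mathcal C\varphi(n+1,\phi).
\]
So $H_\alpha$ becomes the direct integral of the Jacobi matrices
\begin{equation}\label{jacobi}
J_\phi u(n)=w_n(\phi)u(n+1)+\overline{w_{n-1}(\phi)}\,u(n-1),\qquad w_n(\phi)=1-e(\phi+n\alpha).
\end{equation}
Under $\mathcal C$, the vector $\delta_0$ becomes the constant section $\delta_0$, the operator $X+Y$ becomes multiplication by $n$, and $e(-\beta Y)$ becomes translation of $\phi$ by $\beta$. The first identity in \eqref{cov} also holds for $F(J_\phi)$. In both reductions the fibres of a resolvent depend continuously on the phase, so essential suprema of their norms are maxima.

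\begin{lemma}\label{bottom}
For all $\lambda>0$ and $\alpha\in\T$, $\norm{\ind_{[0,\lambda]}(4-H_\alpha)\delta_0}^2\le C\lambda$. If $\lambda\le1/8$ and $\norm\alpha_\T>\lambda/2$, then $\ind_{[0,\lambda]}(4-H_\alpha)=0$. Consequently,
\begin{equation}\label{measure}
\norm{\ind_{[0,\lambda]}(\calL)\delta_0}_2^2\le C\lambda^2,\qquad\lambda>0.
\end{equation}
\end{lemma}
\begin{proof}
These facts are known; compare \cite{BVZ}. The entries of $H_\alpha$ have the same moduli as those of $H_0$. Expanding the exponential gives
\[
\ip{e^{-(4-H_\alpha)/\lambda}\delta_0}{\delta_0}\le\ip{e^{-(4-H_0)/\lambda}\delta_0}{\delta_0}\le C\lambda,
\]
which proves the first claim. A unit vector $\varphi$ in the range of the projection satisfies $\norm{(U-1)\varphi}^2+\norm{(V-1)\varphi}^2\le\lambda$. If $\lambda\le1/8$, then $\norm{VU\varphi-\varphi}\le\sqrt{2\lambda}\le1/2$, and
\[
2\norm\alpha_\T\le|e(\alpha)-1|\,|\ip{VU\varphi}\varphi|=|\ip{[U-1,V-1]\varphi}\varphi|\le\lambda.
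\]
This is the second claim. Integration in $\alpha$ gives \eqref{measure}.
\end{proof}

\subsection{Localization and divided differences}

Put $\norm f_{(N)}=\max_{k\le N}\norm{f^{(k)}}_\infty$. The next lemma is the usual finite propagation estimate.

\begin{lemma}\label{local}
Let $f$ be smooth and vanish on $[24,\infty)$. For $r,R\ge1$ and integers $N\ge3$,
\begin{gather*}
\norm{K_{f,r}}_2\le Cr^{-2}\norm f_\infty,\qquad
\norm{\ind_{\rho>rR}K_{f,r}}_2\le C_Nr^{-2}R^{-N}\norm f_{(N)},\\
\norm{K_{f,r}}_1\le C\norm f_{(3)},\qquad
\norm{\ind_{\rho>rR}K_{f,r}}_1\le C_NR^{2-N}\norm f_{(N)}.
\end{gather*}
\end{lemma}
\begin{proof}
The first bound follows from \eqref{measure}. Write $\calL=4-4\cos\Theta$ with $0\le\Theta\le\pi$, and put $g(\vartheta)=f(r^2(4-4\cos\vartheta))$. This even periodic function is supported in $|\vartheta|\le6/r$ modulo $2\pi$, and $|g^{(N)}|\le C_Nr^N\norm f_{(N)}$. Choose an even Schwartz function $\kappa$ with $\widehat\kappa\in C_c^\infty((-1,1))$ equal to one near zero, and let $g_1$ be the convolution of $g$ with $rR\,\kappa(rR\,\cdot)$. Then $g_1(\Theta)$ is a polynomial in $\calL$ of degree at most $rR$, so its kernel vanishes where $\rho>rR$. Using Taylor's formula for $|\vartheta|\le12/r$ and the decay of $\kappa$ elsewhere, we get
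\[
|g(\vartheta)-g_1(\vartheta)|\le C_NR^{-N}(1+r|\vartheta|)^{-3}\norm f_{(N)},\qquad|\vartheta|\le\pi.
\]
By \eqref{measure}, the spectral measure of $\Theta$ at $\delta_0$ gives mass at most $C\vartheta^4$ to $[0,\vartheta]$. This proves the second bound. The other two follow by Cauchy--Schwarz on dyadic annuli.
\end{proof}

Whereas \cite{HY} averages over dilations, we take a square sum of divided differences over sampling points. The result is the operator Bernstein inequality of Peller; see \cite{AP}.

\begin{lemma}\label{bernstein}
Let $J$ and $\Pi$ be bounded self-adjoint operators with $[\Pi,J]$ of finite rank. For $F\in\calB_t$,
\[
\norm{[\Pi,F(J)]}_{\mathrm{tr}}\le Ct\,\norm{[\Pi,J]}_{\mathrm{tr}}.
\]
\end{lemma}
\begin{proof}
Let $F^{[1]}(E,E')=(F(E)-F(E'))/(E-E')$. As a function of $E'$, it has exponential type at most $t$ and is square integrable on $\R$. With $E_k=\pi k/t$, the sampling theorem gives
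\[
F^{[1]}(E,E')=\sum_{k\in\Z}a_k(E)b_k(E'),\qquad a_k(E)=F^{[1]}(E,E_k),\quad b_k(E')=\frac{\sin t(E'-E_k)}{t(E'-E_k)}.
\]
The terms are $O(k^{-2})$ locally uniformly on $\mathbb C^2$. We may therefore substitute left and right multiplication by $J$ for $E$ and $E'$. The power series of $F$ then shows that
\[
[\Pi,F(J)]=\sum_ka_k(J)[\Pi,J]b_k(J).
\]
On $\R$ we have $\sum b_k^2=1$, and $|a_k(E)|\le\min\{t,2/|E-E_k|\}$ gives $\sum|a_k|^2\le Ct^2$. Hence $\sum_k\norm{a_k(J)u}\norm{b_k(J)v}\le Ct\norm u\norm v$. Apply this to each term of the singular value decomposition of $[\Pi,J]$.
\end{proof}

\section{Uniform estimates across weak bonds}\label{S3}

For an integer $R\ge1$, let $q(\alpha,R)$ be the least $q\ge1$ with $\norm{q\alpha}_\T\le1/R$.

\begin{lemma}\label{dirichlet}
Let $q=q(\alpha,R)$. Then $q\le R$, and any $q$ consecutive points of an orbit $\phi+k\alpha$ come within $2/q$ of every point of $\T$. Under \eqref{DC}, $q\ge(c_0R)^{1/\nu}$.
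\end{lemma}
\begin{proof}
Dirichlet's theorem gives $q\le R$. Thus $|\alpha-p/q|\le q^{-2}$ for an integer $p$ nearest to $q\alpha$, and $p$ is prime to $q$ by minimality. The $q$ points are therefore obtained by moving each point of a coset of $q^{-1}\Z/\Z$ by at most $1/q$. The last claim is immediate.
\end{proof}

\begin{proposition}\label{tail}
For all $\alpha\in\T$, $F\in\calB_t$ and integers $R\ge1$,
\[
\sum_{|x|+|y|\ge R}|F(H_\alpha)\delta_0(x,y)|^2\le\frac{Ct}{R\,q(\alpha,R)}.
\]
\end{proposition}
\begin{proof}
Put $q=q(\alpha,R)$, $F_\phi=F(J_\phi)$ and $\Pi=\ind_{n\ge1}$. The commutator $[\Pi,J_\phi]$ involves only the bond between $0$ and $1$, and its trace norm is $2|w_0(\phi)|\le4\pi\norm\phi_\T$. Also $\norm{[\Pi,F_\phi]}\le2$. Since $\norm B_{\mathrm{HS}}^2\le\norm B\norm B_{\mathrm{tr}}$, Lemma~\ref{bernstein} gives
\begin{equation}\label{flux}
\sum_{n'\le0<n}\bigl(|F_\phi(n,n')|^2+|F_\phi(n',n)|^2\bigr)=\norm{[\Pi,F_\phi]}_{\mathrm{HS}}^2\le Ct\norm\phi_\T.
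\end{equation}
Integrate over $I=\{\phi:\norm\phi_\T\le2/q\}$. The right side contributes at most $Ct/q^2$. In the first sum on the left, write $n'=-k$ and $n=l-k$ with $0\le k<l$. By covariance,
\[
\int_I\sum_{n'\le0<n}|F_\phi(n,n')|^2\,d\phi
=\sum_{l\ge1}\int_\T|F_\phi(l,0)|^2\,\#\{0\le k<l:\phi+k\alpha\in I\}\,d\phi.
\]
The second sum gives the same expression with $F_\phi(-l,0)$ and $\#\{1\le k\le l:\phi-k\alpha\in I\}$. For $l\ge R$, both counts are at least $\lfloor R/q\rfloor\ge R/(2q)$ by Lemma~\ref{dirichlet}. Therefore
\[
\sum_{|x+y|\ge R}|F(H_\alpha)\delta_0(x,y)|^2=\sum_{|l|\ge R}\int_\T|F_\phi(l,0)|^2\,d\phi\le\frac{Ct}{qR}.
\]
By \eqref{rot}, the same holds with $x-y$ in place of $x+y$. Finally, $|x|+|y|=\max|x\pm y|$.
\end{proof}

\begin{corollary}\label{average}
Estimate \eqref{weighted} holds for every $F\in\calB_t$.
\end{corollary}
\begin{proof}
For each $q\le R$, the set of $\alpha$ with $q(\alpha,R)=q$ has measure at most $2/R$. Apply \eqref{planch} and Proposition~\ref{tail} to $F(4-\cdot)\in\calB_t$. The left side of \eqref{weighted} is at most $\sum_{q\le R}(2/R)\,Ct/(qR)$.
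\end{proof}

\section{Two reflected half-lines and the diffusion exponent}\label{S4}

In this section $\alpha$ satisfies \eqref{DC} with $1\le\nu<2$, constants may depend on $c_0$ and $\nu$, and $\sigma=1-\nu/2\in(0,1/2]$. For $E\in\R$ and $0<\eta\le1$ put
\[
A=\eta(H_\alpha-E-i\eta)^{-1},\qquad D=D(E,\eta)=\norm{XA\delta_0}.
\]
Since $[X,H_\alpha]$ is bounded, so is $[X,A]$, and $D$ is finite. We bound $\norm{[X,A]}$ from below by a spectral measure and from above by a power of $D$.

\subsection{The coupling of the two half-lines}

Let $\mu$ be the spectral measure of $J_0$ at $\delta_1$. It is a probability measure supported in $\Spec J_0\subset\Spec H_\alpha$.

\begin{lemma}\label{mirror}
We have $\mu([E-\eta,E+\eta])\le2\eta\,\norm{[X,A]}$.
\end{lemma}
\begin{proof}
Let $G_\phi=(J_\phi-E-i\eta)^{-1}$. The chiral fibres of $e(-\beta Y)Ae(\beta Y)$ are $\eta G_{\phi+\beta}$. Hence $\eta\norm{G_\beta-G_0}\le2\pi|\beta|\norm{[Y,A]}$. Letting $\beta\to0$ and using \eqref{rot}, we obtain
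\[
\eta\norm{G_0J'G_0}\le2\pi\norm{[X,A]},\qquad J'=\partial_\phi J_\phi|_{\phi=0}.
\]
Since $w_0(0)=0$, the operator $G_0$ commutes with $\Pi=\ind_{n\ge1}$. The block $(1-\Pi)J'\Pi$ has a single nonzero entry, in position $(0,1)$, of modulus $2\pi$. Thus
\[
\norm{G_0J'G_0}\ge\norm{G_0(1-\Pi)J'\Pi G_0}=2\pi\norm{G_0\delta_0}\norm{G_0^*\delta_1}.
\]
Now $|w_{-n}(0)|=|w_n(0)|$. Up to a diagonal unitary operator, the reflection $n\mapsto1-n$ therefore exchanges the two halves of $J_0$, and $\delta_0$ also has spectral measure $\mu$. It follows that
\[
\norm{G_0\delta_0}\norm{G_0^*\delta_1}=\int\frac{d\mu(E')}{(E'-E)^2+\eta^2}\ge\frac{\mu([E-\eta,E+\eta])}{2\eta^2}.\qedhere
\]
\end{proof}

\subsection{From second moments to exponential decay}

Suppose that a bounded matrix $B$ satisfies $B(x,x')=0$ for $|x-x'|>R$. Divide $\Z$ into intervals $W$ of $R$ points, and let $3W$ be the union of $W$ and its two neighbours. Then $B\ind_W=\ind_{3W}B\ind_W$, and each point lies in three of the sets $3W$. Hence
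\begin{equation}\label{band}
\norm B\le\sqrt3\,\sup_W\norm{B\ind_W}\le\sqrt3\,\sup_W\norm{\ind_{3W}B\ind_{3W}}.
\end{equation}
For a finitely supported function $k$ on $\Z^2$, define a matrix on $\Z$ by
\[
\Op_\theta(k)(x+m,x)=\sum_yk(m,y)\,e\bigl(-y(\theta+x\alpha)\bigr).
\]
For $\nu=1$, the next estimate has the exponent of a one-dimensional Bernstein inequality, although $k$ has two variables. A related use of the Diophantine condition is made in \cite{BGS}.

\begin{lemma}\label{sieve}
If $R\ge1$ is an integer and $k$ is supported in $[-R,R]^2$, then $\norm{\Op_\theta(k)}\le CR^{\nu/2}\norm k_2$ for every $\theta$.
\end{lemma}
\begin{proof}
The large sieve inequality \cite{Mon} states that, for $\delta$-separated points $\theta_i\in\T$,
\[
\sum_i\Big|\sum_{|y|\le R}c_ye(-y\theta_i)\Big|^2\le(2R+1+\delta^{-1})\sum_y|c_y|^2.
\]
If $W$ is an interval of $R$ integers, the points $\theta+x\alpha$, $x\in W$, are $c_0R^{-\nu}$-separated. Apply the inequality for each $m$ and sum. This gives $\norm{\Op_\theta(k)\ind_W}_{\mathrm{HS}}^2\le CR^\nu\norm k_2^2$, and \eqref{band} finishes the proof.
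\end{proof}

\begin{proposition}\label{reverse}
If $E\in\Spec H_\alpha$ and $0<\eta\le1$, then $\norm{[X,A]}\le CD^{\nu/\sigma}$.
\end{proposition}
\begin{proof}
Write $A_\theta=\eta(h_{\alpha,\theta}-E-i\eta)^{-1}$. Since $E$ lies in the spectrum, $\max_\theta\norm{A_\theta}=\norm A=1$.

\medskip\noindent\emph{Step 1: Approximation by a band matrix.}
Let $k=A\delta_0$. For $j\ge0$, let $k_j$ be its restriction to $2^{j-1}<\max\{|x|,|y|\}\le2^j$. By \eqref{rot}, $\sum(x^2+y^2)|k|^2=2D^2$, so $\norm{k_j}_2\le C2^{-j}D$. Lemma~\ref{sieve}, applied to $k_j$ and $yk_j$, gives
\[
\norm{\Op_\theta(k_j)}\le CD2^{-j\sigma},\qquad\norm{\partial_\theta\Op_\theta(k_j)}\le CD2^{j(1-\sigma)}.
\]
The series $k(0,0)+\sum_j\Op_\theta(k_j)$ converges in norm, uniformly in $\theta$. By \eqref{cov} and continuity, its sum is $A_\theta$ for every $\theta$. Summing the two bounds yields
\[
\norm{A-k(0,0)}\le CD,\qquad\norm{A_\theta-A_{\theta'}}\le CD\norm{\theta-\theta'}_\T^\sigma.
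\]

The spectral measure of $H_\alpha$ at $\delta_0$ has variance $4$, so some point of $\Spec H_\alpha$ is at distance at least $2$ from $E$. Hence $\Spec A$ contains $i$ and a point of modulus at most $1/2$. This forces $\norm{A-k(0,0)}\ge1/4$, and so $D\ge c$.

We can therefore choose an integer $R_0=2^{j_0}\le CD^{1/\sigma}$ such that the matrix $B_\theta=k(0,0)+\sum_{j\le j_0}\Op_\theta(k_j)$, which has band width $R_0$, satisfies
\begin{equation}\label{approx}
\norm{A_\theta-B_\theta}\le\tfrac1{100},\qquad\text{and}\qquad
\norm{A_\theta-A_{\theta'}}\le\tfrac1{100}\ \text{ if }\norm{\theta-\theta'}_\T\le1/R_0.
\end{equation}

\medskip\noindent\emph{Step 2: Every long interval is resonant.}
Choose $\theta_0$ with $\norm{A_{\theta_0}}=1$. By \eqref{band} and \eqref{approx}, some interval $W_0$ of $3R_0$ points has $\norm{\ind_{W_0}B_{\theta_0}\ind_{W_0}}\ge0.56$. Consequently,
\[
\norm{\ind_{W_0}A_{\theta'}\ind_{W_0}}\ge\tfrac12\qquad\text{if }\norm{\theta'-\theta_0}_\T\le1/R_0.
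\]
Let $N=\lceil(2R_0)^\nu/c_0\rceil$ and $R=N+3R_0$, so that $R\le CD^{\nu/\sigma}$. By Lemma~\ref{dirichlet}, any $N$ consecutive integers include an $l$ with $\norm{\theta+l\alpha-\theta_0}_\T\le1/R_0$. Every interval $[u-R,u]$ contains $N$ consecutive translates $W_0+l$. By \eqref{cov},
\begin{equation}\label{resonant}
\norm{\ind_{[u-R,u]}A_\theta\ind_{[u-R,u]}}\ge\tfrac12\qquad\text{for all }u\in\Z,\ \theta\in\T.
\end{equation}

\medskip\noindent\emph{Step 3: Decay of the Weyl solutions.}
Fix $\theta$. The matrix $A_\theta$ is symmetric, and $A_\theta(x,x')=\psi_-(x)\psi_+(x')$ for $x\le x'$, where $\psi_\pm$ are suitably normalized solutions that are square summable at $\pm\infty$. Put
\[
a(u)=\norm{\ind_{x\le u}\psi_-},\qquad b(u)=\norm{\ind_{x\ge u}\psi_+}.
\]
For $u\le v$ we have $\norm{\ind_{x\le u}A_\theta\ind_{x\ge v}}=a(u)b(v)$. Since $R>R_0$, \eqref{approx} gives
\[
a(u)b(u+R)\le\tfrac1{100}.
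\]
Bounding the norm in \eqref{resonant} by the Hilbert--Schmidt norm gives
\[
\sqrt2\,a(u)b(u-R)\ge\tfrac12.
\]
Dividing, we find $b(u+R)\le\frac12b(u-R)$ for every $u$. Hence $a(u)b(u+(2l+1)R)\le2^{-l}$ for all $l\ge0$. With $W_m=[mR,(m+1)R)$, this estimate, symmetry and $\norm{A_\theta}\le1$ imply
\[
\norm{\ind_{W_{m+l}}A_\theta\ind_{W_m}}\le C2^{-|l|/2},\qquad m,l\in\Z.
\]
Let $\widetilde X$ be multiplication by $R\lfloor x/R\rfloor$. Then $\norm{X-\widetilde X}\le R$, and
\[
\norm{[\widetilde X,A_\theta]}\le\sum_lR|l|\,\Big\|\sum_m\ind_{W_{m+l}}A_\theta\ind_{W_m}\Big\|\le CR.
\]
Thus $\norm{[X,A_\theta]}\le CR\le CD^{\nu/\sigma}$, uniformly in $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmB}]
For the upper bounds, let $P_t(R)=\norm{\ind_{|x|\ge R}e^{-itH_\alpha}\delta_0}^2$. Proposition~\ref{tail} and Lemma~\ref{dirichlet} give $P_t(R)\le CtR^{-1-1/\nu}$. The exponential series gives
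\[
P_t(R)^{1/2}\le\sum_{k\ge R}\frac{(4t)^k}{k!}\le2^{-R}e^{8t},
\]
so $P_t(R)\le2^{-R}$ for $R\ge24t$. Therefore
\[
M_\alpha(t)\le\sum_{R\ge1}2R\,P_t(R)\le C+Ct\sum_{1\le R\le24t}R^{-1/\nu}.
\]
This proves the upper bounds for $M_\alpha$, and integration gives those for $\overline M_\alpha$.

For the lower bounds, let $\eta=2/T$ and $\tau=2\sigma/\nu=2/\nu-1\in(0,1]$. Lemma~\ref{mirror} and Proposition~\ref{reverse} show that
\[
D(E,\eta)^2\ge c\,\eta^{-\tau}\mu([E-\eta,E+\eta])^\tau\ge c\,\eta^{-\tau}\mu([E-\eta,E+\eta]),\qquad E\in\Spec H_\alpha.
\]
Let $\mathcal E$ be a maximal $\eta$-separated subset of $\Spec H_\alpha$. The corresponding intervals cover the support of $\mu$, so
\begin{equation}\label{sumrule}
\sum_{E\in\mathcal E}D(E,\eta)^2\ge c\,\eta^{-\tau}.
\end{equation}
On the other hand, $D(E,\eta)$ is the norm of
\[
f(E)=i\eta\int_0^\infty e^{itE-\eta t}\,Xe^{-itH_\alpha}\delta_0\,dt,
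\]
and $\norm{f(E)}^2\le2\int_E^{E+\eta}(\eta^{-1}\norm f^2+\eta\norm{f'}^2)$. Sum over $\mathcal E$ and apply Plancherel's theorem:
\[
\sum_{E\in\mathcal E}D(E,\eta)^2\le4\pi\eta\int_0^\infty(1+\eta^2t^2)e^{-2\eta t}M_\alpha(t)\,dt\le C\,\overline M_\alpha(T).
\]
With \eqref{sumrule}, this gives $\overline M_\alpha(T)\ge cT^\tau$. Letting $\nu$ decrease to $1$ proves \eqref{exponent}.
\end{proof}

\section{Weighted kernel estimates}\label{S5}

We return to the group. At the scale of the lattice, Corollary~\ref{average} is all that is needed.

\begin{proposition}\label{global}
For $\ee>0$, $t\ge2$ and $F\in\calB_t$, we have $\norm{K_F}_1\le C_\ee t^{3/2+\ee}$.
\end{proposition}
\begin{proof}
Multiply $F$ by a fixed cutoff equal to one on $[0,8]$, which does not change $F(\calL)$. Lemma~\ref{local}, with $r=1$ and $N$ large, bounds the sum over $\rho>t^{1+\ee}$ by $C_\ee$. On the remaining ball, $|z|\le t^{2+2\ee}$. The points with $x=y=0$ contribute at most $Ct^{1+\ee}\norm{K_F}_2\le Ct^{1+\ee}$. By Cauchy--Schwarz and \eqref{weighted}, those with $R\le|x|+|y|<2R$ contribute at most
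\[
C\bigl(R^2t^{2+2\ee}\bigr)^{1/2}\bigl(tR^{-2}\log(2R)\bigr)^{1/2}.
\]
Sum over dyadic $R\le t^{1+\ee}$ and decrease $\ee$.
\end{proof}

At energy $r^{-2}$ this estimate loses a power of $r$. There, however, $\norm\alpha_\T=O(r^{-2})$ by Lemma~\ref{bottom}, so the wells are far apart. As for the escaping well in \cite{HY}, an estimate of Agmon type \cite{Agm} shows that the distant wells are hardly reached. Fix $\psi\in C_c^\infty((1,20))$ equal to one on $[2,16]$, and $\psi_1\in C_c^\infty((0,24))$ equal to one on $[1,20]$.

\begin{lemma}\label{wells}
Let $0<\ee<1$, $T^\ee\ge200$ and $F\in\calB_T$. If $r\ge T^\ee$ is an integer and $T^\ee\le R\le T^2$, then
\[
\sum_{\max\{|x|,|y|\}\ge rR}\ \sum_z|K_{F\psi,r}(x,y,z)|^2\le C_\ee r^{-4}R^{-1}.
\]
\end{lemma}
\begin{proof}
By \eqref{rot} it suffices to treat $|x|\ge rR$. Use \eqref{planch} with $|\alpha|\le1/2$. By Lemma~\ref{bottom}, the frequencies $|\alpha|>12r^{-2}$ contribute nothing, and those with $|\alpha|<48r^{-2}R^{-1}$ contribute $O(r^{-4}R^{-1})$. Fix one of the remaining $\alpha$ and any $\theta$. Put
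\[
L=4-h_{\alpha,\theta}=-\Delta_\Z+4\sin^2\pi(\theta+\alpha x),\qquad P=\ind_{[0,24r^{-2}]}(L),\qquad N=\lfloor T^\ee/100\rfloor.
\]

The set of real $x$ with $\norm{\theta+\alpha x}_\T<3/r$ is a union of intervals, the wells, of length at most $rR/8$. The gaps between them have length at least $r^2/24$, and outside the wells the potential exceeds $100r^{-2}$. Since $2N+3\le\min\{R/8,r/24\}$, the interval $[rR/2,rR]$ contains an interval of length $(2N+3)r$ that meets no well: take the initial one, or else the one following the first well that it meets. So there is an integer $k$ such that all the intervals
\[
I_j=[k-(N-j)r,\ k+(N+1-j)r],\qquad0\le j\le N,
\]
lie in $[rR/2,rR]$ and avoid the wells.

Let $\omega$ equal one on $I_{j+1}$, decrease linearly to zero at the endpoints of $I_j$, and vanish elsewhere. For a unit vector $u$ in the range of $P$,
\begin{align*}
100r^{-2}\norm{\omega u}^2\le\ip{L\omega u}{\omega u}
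&=\Re\ip{\omega Lu}{\omega u}+\sum_x(\omega(x+1)-\omega(x))^2\,\Re\bigl(u(x+1)\overline{u(x)}\bigr)\\
&\le25r^{-2}\norm{\ind_{I_j}P}^2.
\end{align*}
Here we used that $Lu$ lies in the range of $P$ and has norm at most $24r^{-2}$. By induction, $\norm{\ind_{[k,k+r]}P}\le2^{-N}$.

Now let $v=\psi_1(r^2L)\delta_0$ and $u_t=e^{itr^2L}v$. Let $\omega$ vanish for $x\le k$, equal one for $x\ge k+r$, and be linear in between. Since $\sum_x|u_t(x+1)-u_t(x)|^2\le24r^{-2}\norm v^2$,
\[
\Big|\frac d{dt}\ip{\omega u_t}{u_t}\Big|\le2r\sum_{k\le x<k+r}|u_t(x+1)-u_t(x)|\,|u_t(x)|\le10\cdot2^{-N}\norm v^2.
\]
The negative half-line is treated in the same way. Hence
\[
\norm{\ind_{|x|\ge rR}u_t}^2\le\norm{\ind_{|x|\ge rR/2}v}^2+20|t|2^{-N}\norm v^2.
\]
For $f=F\psi$ we have $f(r^2L)\delta_0=f(r^2L)v$ and $\int|\widehat f(t)|(1+|t|)\,dt\le C\norm f_{(2)}\le CT^2$. Fourier inversion gives
\[
\norm{\ind_{|x|\ge rR}f(r^2L)\delta_0}^2\le CT^4\bigl(\norm{\ind_{|x|\ge rR/2}v}^2+2^{-N}\norm v^2\bigr).
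\]
Integrate in $\theta$ and $\alpha$. By Lemma~\ref{local} applied to $\psi_1$, the result is at most $C_mr^{-4}T^4(R^{-m}+2^{-N})$ for every $m$. For large $m$ this is at most $C_\ee r^{-4}T^{-2}\le C_\ee r^{-4}R^{-1}$.
\end{proof}

\begin{proposition}\label{uniform}
For $\ee>0$, $T\ge2$, $F\in\calB_T$ and all integers $r\ge1$,
\[
\norm{K_{F\psi,r}}_1\le C_\ee T^{3/2+\ee}.
\]
\end{proposition}
\begin{proof}
It suffices to obtain the exponent $3/2+O(\ee)$ for $\ee<1$. Lemma~\ref{local} covers the case $T^\ee<200$. If $r<T^\ee$, write $K_{F\psi,r}=K_{F,r}*K_{\psi,r}$. The second factor is bounded in $\ell^1$ by Lemma~\ref{local}, and Proposition~\ref{global} applies to the first with $t=r^2T\le T^{1+2\ee}$.

Suppose that $r\ge T^\ee\ge200$. The region $\rho>rT^{1+\ee}$ contributes $O_\ee(1)$ by Lemma~\ref{local}. On its complement, $|z|\le r^2T^{2+2\ee}$. Since $\norm{K_{F\psi,r}}_2\le Cr^{-2}$, the part with $\max\{|x|,|y|\}<rT^\ee$ contributes $O(T^{1+2\ee})$. By Lemma~\ref{wells}, the part with $rR\le\max\{|x|,|y|\}<2rR$ contributes at most
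\[
C_\ee\bigl(r^4R^2T^{2+2\ee}\bigr)^{1/2}\bigl(r^{-4}R^{-1}\bigr)^{1/2}=C_\ee R^{1/2}T^{1+\ee}.
\]
Sum over $R=2^jT^\ee\le T^{1+\ee}$, $j\ge0$.
\end{proof}

\section{The multiplier theorem and sharpness}\label{S6}

For a function $K$ on $\Gamma$, define its H\"ormander constant by
\[
[K]=\sup_{v\ne0}\sum_{\rho(g)>2\rho(v)}|K(v^{-1}g)-K(g)|.
\]

\begin{proposition}\label{hormander}
Let $\ee>0$, $T\ge2$ and $F_j\in\calB_T$ for $j\ge0$. The operator $\sum_{j\ge0}(F_j\psi)(4^j\calL)$ has norm at most $C$ on $\ell^2$, and its kernel $K$ satisfies $[K]\le C_\ee T^{3/2+\ee}$.
\end{proposition}
\begin{proof}
The spectral supports have bounded overlap, which gives the $\ell^2$ bound. Also $K=\sum_jK_j$ in $\ell^2$, where $K_j=K_{F_j\psi,r}$ and $r=2^j$.

Let $S=K_{\psi_1,r}$. For $\gamma\in\Sigma$, the symmetry $S(g^{-1})=S(g)$ gives
\[
\norm{S(\gamma^{-1}\cdot)-S}_2^2=\norm{S(\cdot\,\gamma)-S}_2^2\le\ip{\calL S}S\le Cr^{-6}.
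\]
Hence $\norm{S(v^{-1}\cdot)-S}_2\le C\rho(v)r^{-3}$. Suppose that $0<\rho(v)\le r$, and put $R=(r/\rho(v))^{1/4}$. Use Cauchy--Schwarz on the ball of radius $2rR$ and Lemma~\ref{local} outside it. This gives $\norm{S(v^{-1}\cdot)-S}_1\le C(\rho(v)/r)^{1/2}$. Since $K_j=S*K_j$, Proposition~\ref{uniform} yields
\[
\norm{K_j(v^{-1}\cdot)-K_j}_1\le C_\ee T^{3/2+\ee}(\rho(v)/r)^{1/2},
\]
which is summable over the scales $r\ge\rho(v)$.

If $\rho(g)>2\rho(v)$, then both $g$ and $v^{-1}g$ have length greater than $\rho(v)$. For the scales with $R=\rho(v)/r\ge T^2$, Lemma~\ref{local} with $N=6$ bounds the contribution of $K_j$ by $CR^{-4}T^6\le C/R$. This is also summable. There remain $O(\log T)$ scales, and Proposition~\ref{uniform} applies to each.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmA}]
Assume $\norm F_{C^s,\sloc}=1$. Choose $\psi_0\in C_c^\infty((2,16))$ with $\sum_{j\in\Z}\psi_0(4^j\lambda)=1$ for $\lambda>0$, and put $G_j=F(4^{-j}\cdot)\psi_0$. The spectrum of $\calL$ lies in $[0,8]$, and $0$ is not an eigenvalue by \eqref{measure}. Thus $F(\calL)=\sum_{j\ge0}(G_j\psi)(4^j\calL)$.

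The $G_j$ are bounded in $C^s$. Their Littlewood--Paley decompositions therefore have the form
\[
G_j=C\sum_{T=2,4,8,\dots}T^{-s}F_{j,T},\qquad F_{j,T}\in\calB_T.
\]
This gives $F(\calL)=C\sum_TT^{-s}\mathcal T_T$, where each $\mathcal T_T$ is an operator as in Proposition~\ref{hormander}. The group $\Gamma$, with the word metric and counting measure, is a space of homogeneous type. By the Calder\'on--Zygmund theorem \cite[Chapter III]{CW}, the weak type $(1,1)$ norm of a convolution operator is at most a constant times the sum of its $\ell^2$ norm and its H\"ormander constant. For $s>3/2$, both quantities are summable in $T$ with the weight $T^{-s}$. This proves the weak type estimate.

The same theorem and Marcinkiewicz interpolation give
\[
\norm{\mathcal T_T}_{p\to p}\le C_{p,\ee}T^{(3/2+\ee)(2/p-1)},\qquad1<p\le2.
\]
The series converges on $\ell^p$ when $s>3(1/p-1/2)$ and $\ee$ is small. Duality gives the case $p>2$.

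For sharpness we transplant to the continuous Heisenberg group $\mathbb H$, which is $\R^3$ with the product \eqref{law}. Let $\calL_{\mathbb H}=-\partial_x^2-(\partial_y+x\partial_z)^2$, and let $d_r(x,y,z)=(x/r,y/r,z/r^2)$. On $L^2(\mathbb H)$ define
\[
\calL_rf(g)=r^2\sum_{\gamma\in\Sigma}\bigl(f(g)-f(g\,d_r\gamma)\bigr).
\]
This operator acts as $r^2\calL$ on each left coset of the lattice $d_r\Gamma$. If the $\ell^p$ estimate of the theorem holds for some $s$, then integration over the cosets gives
\[
\norm{F(\calL_r)}_{L^p\to L^p}\le C\norm F_{C^s,\sloc},
\]
uniformly in $r$. By Taylor's formula, $\calL_rf\to\calL_{\mathbb H}f$ in $L^2$ as $r\to\infty$ for all $f$ in the core $C_c^\infty(\mathbb H)$. Hence $F(\calL_r)\to F(\calL_{\mathbb H})$ strongly for bounded continuous $F$. By Fatou's lemma, $F(\calL_{\mathbb H})$ satisfies the same bound.

We now use \cite[Theorem 1.1(i)]{MMN}. For $\calL_{\mathbb H}$, it states that an estimate
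\[
\norm{F(\calL_{\mathbb H})}_{L^p\to L^p}\le C\sup_{r\ge0}\norm{\chi F(r\cdot)}_{L^\infty_a}
\]
for all Schwartz functions $F$ requires $a\ge3|1/p-1/2|$. Here $L^\infty_a$ is the Bessel potential space, which embeds in $C^s$ for every $a>s$. It follows that $s\ge3|1/p-1/2|$. Finally, a weak type estimate of order $s$ implies the $\ell^p$ estimate of the same order for all $1<p<2$, and so requires $s\ge3/2$.
\end{proof}

\end{document}
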